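\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\ulim}{\lim_{\mathcal{U}}}

\title{Cutoff of Glauber Dynamics from Typical Initial States\\ with Applications to Spectrally Independent Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

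\begin{document}
\maketitle

\begin{abstract}
We prove that Glauber dynamics started from a typical configuration has total variation cutoff for every spin system on a bounded-degree graph that satisfies a log-Sobolev inequality uniformly over pinnings. The cutoff occurs at time $\max_k (\log k)/(2\lambda_k)$, where $\lambda_1\le\lambda_2\le\cdots$ are the relaxation rates of the dynamics. The result covers the hard-core and Ising models up to the tree uniqueness threshold, matchings at every fugacity, and colorings with $11\Delta/6$ colors, on all graphs of maximum degree $\Delta$. Earlier theorems for bounded-degree graphs, which also treat the worst initial state, need subexponential volume growth or a smaller range of parameters.
\end{abstract}

\section{Introduction}

A \emph{spin system} on a graph $G$ with a set $V$ of $n$ vertices is a distribution on $[q]^V$ of the form
\begin{equation}\label{eq:gibbs}
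\mu(x)\ \propto\ \prod_{i\in V} w_i(x_i)\prod_{i\sim j} w_{ij}(x_i,x_j),
\end{equation}
with nonnegative weights. Examples include the Ising and Potts models, the hard-core model on independent sets, and uniformly random proper colorings. The standard way to sample from $\mu$ is the \emph{Glauber dynamics} $(X_t)_{t\ge0}$, in which each vertex, at rate one, redraws its spin conditionally on all the others. We write $d_x(t)$ for the total variation distance between $\mu$ and the law of $X_t$ given $X_0=x$.

On bounded-degree graphs, the order of the mixing time is now known in great generality. The method of spectral independence \cite{ALO20,CLV21,BCC22} gives a log-Sobolev inequality with a constant independent of $n$, and hence mixing in time $O(\log n)$. For the hard-core model this holds all the way to the uniqueness threshold of the regular tree.

It has long been expected that such fast mixing comes with \emph{cutoff} \cite{Dia96,LLP10}: the distance should fall from near $1$ to near $0$ within a window of length $o(\log n)$. Lubetzky and Sly \cite{LS14} deduced cutoff for the Ising model from a log-Sobolev inequality, provided that the balls of $G$ grow subexponentially. This hypothesis excludes regular trees, random regular graphs and expanders. On arbitrary graphs, the available methods are information percolation \cite{LS17} and curvature \cite{PS25,PS26}, and both have required weak interactions. Whether cutoff holds throughout the log-Sobolev regime on arbitrary bounded-degree graphs has remained open, to our knowledge, both for the worst initial state and for a typical one.

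We settle this problem for typical initial states, and we identify the cutoff time. Let $-H$ be the generator of the dynamics, let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H$, and set
\begin{equation}\label{eq:T}
T=\max_{k\ge1}\frac{\log k}{2\lambda_k}.
\end{equation}
The following is a consequence of Theorem~\ref{thm:main} and Markov's inequality.

\begin{theorem}\label{thm:informal}
Consider spin systems with $n\to\infty$ non-constant spins, with $q$ and the maximum degree bounded, and with log-Sobolev constant bounded below uniformly over all pinnings. For every fixed $\ve\in(0,1/2)$, all initial states $x$ outside a set of $\mu$-measure $n^{-\Omega(1)}$ satisfy
\[
d_x\big((1-\ve)T\big)\ge 1-n^{-\Omega(1)}\qquad\text{and}\qquad d_x\big((1+\ve)T\big)\le n^{-\Omega(1)}.
\]
\end{theorem}

\begin{corollary}\label{cor:models}
Fix $\Delta\ge3$. The conclusion of Theorem~\ref{thm:informal} holds on every sequence of graphs of maximum degree at most $\Delta$ for all totally connected, marginally bounded, spectrally independent spin systems. In particular it holds for each of the following, with fixed parameters:
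\begin{enumerate}
\item the hard-core model with positive fugacity less than $(\Delta-1)^{\Delta-1}/(\Delta-2)^{\Delta}$;
\item the Ising model with coupling $J$ satisfying $(\Delta-1)\tanh|J|<1$, in any external field;
\item the monomer-dimer model with any positive fugacity, where $n$ is the number of edges;
\item proper $q$-colorings with $q\ge 11\Delta/6$, or with $q\ge1.77\Delta$ if the graphs are triangle-free.
\end{enumerate}
\end{corollary}

We make a few comments on the scope of these results.
\begin{itemize}
\item We assume no monotonicity, symmetry, curvature bound or growth condition. We do not assume decay of correlations under worst-case boundary conditions either.
\item The statement is false for general Markov chains with a log-Sobolev inequality. Adding a move that redraws the whole configuration at rate $1/T$ preserves the inequality but multiplies $d_x(t)$ by $e^{-t/T}$, which destroys cutoff. A proof must therefore use that updates are local.
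\item The discrete-time chain has cutoff from typical states at $nT$ steps. The upper bound has the same proof, since $I-H/n$ is positive semidefinite. The lower bound follows from monotonicity of the distance and concentration of the number of updates.
\item We do not prove cutoff from the worst initial state, which may mix later than $T$. Our proof uses a compactness argument, and gives no bound on the window beyond $o(\log n)$.
\end{itemize}

\subsection{Related Work}
Levin, Luczak and Peres \cite{LLP10} proved cutoff for the mean-field Ising model. Lubetzky and Sly treated lattices \cite{LS13,LS16}, graphs of subexponential growth \cite{LS14}, and the Ising model on arbitrary graphs when the coupling is at most a small constant times $1/\Delta$ \cite{LS17}. The papers \cite{LS16,LS17} also compare uniformly random initial states with the worst one. Sly and Yang \cite{SY26} recently extended information percolation to the Potts model on tori at sufficiently high temperature. Building on \cite{Sal24}, Pedrotti and Salez \cite{PS25,PS26} derived cutoff from curvature. This covers high-temperature Ising and low-fugacity hard-core models on all bounded-degree graphs, with a bounded window, but does not locate the cutoff. For $L^p$ distances with $p>1$, cutoff follows from general spectral arguments \cite{CS08}. Theorem~\ref{thm:informal} says that, from a typical state, total variation mixing happens no earlier than mixing in the averaged $L^2$ distance. Typical initial states are also the natural setting for cutoff of random walks on sparse random graphs \cite{BLPS18}.

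Our proof uses several ideas from elsewhere. We think of the low spectrum of $H$ as consisting of particles created by local observables. This picture appears in Minlos's work on Glauber dynamics at very high temperature \cite{Min96}, and in the study of translation-invariant gapped quantum systems \cite{HMN13}. We bound the variance of a bilinear function by noting that its increments are linear functions, as Daskalakis, Dikkala and Kamath \cite{DDK17} and Gheissari, Lubetzky and Peres \cite{GLP18} did for polynomials of the Ising model. Section~\ref{sec:hodge} adapts to vector fields the local-to-global and shattering arguments of \cite{AL20,CLV21}.

\subsection{Organization}
Section~\ref{sec:prelim} collects notation and standard facts. Section~\ref{sec:cutoff} proves cutoff, given the existence of many slowly relaxing sums of local functions. Section~\ref{sec:slow}, which is the main part of the argument, shows that such sums exist.

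\section{Preliminaries}\label{sec:prelim}

The graph $G$ has maximum degree at most $\Delta$, where $\Delta\ge2$. We write $d(i,j)$ for graph distance and $B(i,r)$ for the ball of radius $r$ around $i$, so $|B(i,r)|\le2\Delta^r$. Let $\Omega$ be the support of $\mu$ and $\Omega_S$ its projection to $S\subseteq V$. For $z\in\Omega_S$, let $\one_z$ be the indicator of $\{x_S=z\}$ and $\mu(z)$ its mean. Functions are real-valued and defined on $\Omega$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mu)$, and $\|\cdot\|$ also denotes operator norms. We use $|\cdot|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, and $M_f$ for multiplication by $f$.

For $A\subseteq V$, let $P_A$ be conditional expectation given the spins \emph{outside} $A$. This is an orthogonal projection. Set
\[
D_i=I-P_{\{i\}},\qquad H_A=\sum_{i\in A}D_i,\qquad H=H_V .
\]
We use the following consequences of \eqref{eq:gibbs} without comment. If $A\subseteq B$, then $P_AP_B=P_BP_A=P_B$. If $A$ and $B$ are at distance at least $2$, then $P_AP_B=P_BP_A=P_{A\cup B}$. If $f$ depends only on the spins in $S$, then $P_Af$ depends only on the spins in $S$ and those adjacent to $A$, and $M_f$ commutes with $P_A$ when $A\cap S=\emptyset$. Also, $D_j$ remains self-adjoint after conditioning on spins other than $j$, so
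\begin{equation}\label{eq:parts}
P_BM_fD_j=P_BM_{D_jf}\qquad\text{for } j\in B .
\end{equation}
Finally, $\osc_k(f)$ is the maximum of $|f(x)-f(x')|$ over $x,x'\in\Omega$ that agree outside $k$.

\begin{definition}\label{def:system}
A spin system is a \emph{$(\Delta,q,\alpha)$-system} if no spin is almost surely constant, and for every $A\subseteq V$ and every measure $\nu$ obtained from $\mu$ by conditioning on (pinning) the spins outside $A$,
\[
\alpha\,\Ent_\nu(f^2)\le\sum_{i\in A}\E_\nu\big[(D_if)^2\big]\qquad\text{for all } f .
\]
\end{definition}

Constant spins can be deleted, so the first condition loses nothing. Throughout, $\gamma=2\alpha$ and $b=e^{-1/\alpha}$. Constants $c,C>0$ may depend on $\Delta,q,\alpha$ and on radii that have been fixed, but never on $n$.

\begin{proof}[Proof of Corollary~\ref{cor:models} from Theorem~\ref{thm:informal}]
On bounded-degree graphs, total connectivity, marginal boundedness and spectral independence imply that $\Ent(f)$ is at most a constant times the sum of the expected single-site conditional entropies of $f$ \cite{CLV21,BCC22}. These hypotheses are inherited by pinnings. Each single-site conditional law has atoms bounded below, so it satisfies $\Ent(f^2)\le C\,\Var(f)$. This gives Definition~\ref{def:system}. The hypotheses are verified for the listed models in \cite{CLV21}, and for $q\ge11\Delta/6$ in \cite{BCC22,Liu21}.
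\end{proof}

\begin{lemma}\label{lem:basic}
Every $(\Delta,q,\alpha)$-system with $n$ large has the following properties.
\begin{enumerate}
\item $H_A\ge\gamma(I-P_A)$ for all $A\subseteq V$.
\item For every $p<\infty$ there is $s=s(p,\alpha)$ such that $\|e^{-sH}f\|_{L^p}\le\|f\|$ for all $f$.
\item $\log\E e^{f-\E f}\le\frac1{4\alpha}\sum_k\osc_k(f)^2$ for all $f$.
\item Under any pinning, each event $\{x_S=z\}$ has probability either $0$ or at least $b^{|S|}$.
\item There is $\beta_0=C\log n$ such that $\tr e^{-\beta_0H_{V\setminus U}}\le2q^{|U|}$ for all $U\subseteq V$.
\item $T\ge c\log n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Items 1--3 are the usual consequences of a log-Sobolev inequality: the spectral gap bound and hypercontractivity \cite{DS96}, and Herbst's argument. For item 4, apply Definition~\ref{def:system} to the indicator that one spin takes a value of probability $p>0$. This gives $\alpha p\log(1/p)\le p$, so $p\ge b$, and the chain rule handles general $S$.

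For item 5, the operator $H_{V\setminus U}$ is a direct sum over at most $q^{|U|}$ pinnings of $U$. In each of them every state has probability at least $b^n$. By \cite[Theorem 3.7]{DS96}, the $\chi^2$-distance to equilibrium is then at most $1$, from every state, at a time $t=O(\alpha^{-1}\log\log b^{-n})$. The trace of the block at time $2t$ is one plus the average of this distance, so it is at most $2$.

For item 6, pick $m\ge n/(\Delta^2+1)$ vertices at pairwise distance at least $3$. For each such $i$, let $h_i$ be $D_i$ applied to a non-constant function of $x_i$. By item 1, $h_i\ne0$. These functions are centered, orthogonal, and depend on the disjoint balls $B(i,1)$. Hence $\langle f,Hf\rangle\le(\Delta+1)\|f\|^2$ on their span, and $\lambda_m\le\Delta+1$.
\end{proof}

\begin{lemma}\label{lem:detect}
If $A$ is partitioned into independent sets $A_1,\dots,A_K$, then $\sum_{k}(I-P_{A_k})\ge c_K(I-P_A)$.
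\end{lemma}
\begin{proof}
The detectability lemma \cite[Corollary 3]{AAV16} concerns a sum of projections with gap $\gamma$ above its kernel, in which each projection commutes with all but $\Delta$ others. It states that the product of the complementary projections, in any order, has norm at most $(1+\gamma/\Delta^2)^{-1/2}$ on the orthogonal complement of the kernel. So if $P_Af=0$, then
$c\|f\|\le\|f-P_{A_1}\cdots P_{A_K}f\|\le\sum_k\|(I-P_{A_k})f\|$. Both sides of the claimed inequality vanish on the range of $P_A$.
\end{proof}

\begin{lemma}\label{lem:speed}
Let $\mathsf{A}$ be the adjacency matrix of $G$. The dynamics generated by $-H$ from $x$ and by $-H_U$ from $x'$ can be coupled so that they disagree at $j$ at time $t$ with probability at most $\sum_{k\in S}(e^{t\mathsf{A}})_{jk}$, where $S=\{k:x_k\ne x'_k\}\cup(V\setminus U)$.
\end{lemma}
\begin{proof}
Use the same clocks in $U$, and make the same update whenever the neighboring spins agree. The disagreement probabilities satisfy $p_j(t)\le\one\{j\in S\}+\int_0^t\sum_{k\sim j}p_k(s)\,ds$. Now iterate.
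\end{proof}

\subsection{Local Sums}
Fix a radius $R\ge1$. Let $\cI$ be the set of pairs $a=(i,z)$ with $i\in V$ and $z\in\Omega_{B(i,R)}$, and write $i_a=i$. Define
\[
f_a=D_i\one_z,\qquad g_u=\sum_{a\in\cI}u_af_a\quad\text{for } u\in\reals^{\cI}.
\]
Each $f_a$ is centered, is bounded by $1$, and depends only on $B(i_a,R)$. We call $g_u$ a \emph{local sum}.

\begin{definition}
A subspace $\cS\subseteq\reals^{\cI}$ is \emph{$(R,\kappa,\lambda)$-slow} if $\|\one_{[0,\lambda)}(H)\,g_u\|\ge\kappa|u|$ for all $u\in\cS$.
\end{definition}

We will use one simple estimate several times. Suppose that vectors $y^a$ in a Hilbert space have norm at most $M$, and that $y^a\perp y^{a'}$ whenever $d(i_a,i_{a'})>r$. Bounding the row sums of their Gram matrix gives
\begin{equation}\label{eq:schur}
\Big\|\sum_au_ay^a\Big\|\le CM\Delta^{r/2}|u| ,
\end{equation}
where $C$ depends on $R$ but not on $r$.

\begin{lemma}\label{lem:localsums}
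For all $u\in\reals^{\cI}$, all integers $k\ge1$ and all $t\ge0$,
\[
\|g_u\|\le C|u|,\qquad \|H^kg_u\|\le(Ck)^k|u|,\qquad \sum_{l\in V}\osc_l(e^{-tH}g_u)^2\le Ce^{2\Delta t}|u|^2 .
\]
\end{lemma}
\begin{proof}
Applying $H$ to a function of $m$ spins produces at most $m$ nonzero terms, each of no larger norm and depending on at most $m+\Delta$ spins. Hence $\|H^kf_a\|\le(Ck)^k$. The function $H^{2k}f_a$ depends only on $B(i_a,R+2k)$, so it is orthogonal to $f_{a'}$ when $i_{a'}$ is outside this ball. The first two bounds now follow from \eqref{eq:schur}. For the third, let $u_i=(u_{(i,z)})_z$, so that $|\sum_zu_{(i,z)}f_{(i,z)}|\le2|u_i|$ pointwise. By Lemma~\ref{lem:speed},
\[
\osc_l(e^{-tH}g_u)\le4\sum_i|u_i|\sum_{j\in B(i,R)}(e^{t\mathsf{A}})_{jl},
\]
and $\|e^{t\mathsf{A}}\|\le e^{\Delta t}$.
\end{proof}

\section{Cutoff via a Bilinear Statistic}\label{sec:cutoff}

Let $\bar d(t)=\sum_x\mu(x)d_x(t)$. When $X_0\sim\mu$, this is the total variation distance between the law of $(X_0,X_t)$ and $\mu\otimes\mu$. Our main result is the following.

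\begin{theorem}\label{thm:main}
For every $\ve\in(0,1/2)$ there are $c>0$ and $n_0$, depending only on $\Delta,q,\alpha,\ve$, such that every $(\Delta,q,\alpha)$-system with $n\ge n_0$ satisfies
\[
\bar d\big((1-\ve)T\big)\ge1-n^{-c}\qquad\text{and}\qquad\bar d\big((1+\ve)T\big)\le n^{-c}.
\]
\end{theorem}

\subsection{Overview of the Technique}
The upper bound is the usual $L^2$ estimate. For the lower bound we must tell $(X_0,X_t)$ apart from an independent pair. Theorem~\ref{thm:slow} below provides a slow subspace whose dimension is nearly the largest that \eqref{eq:T} allows, and our statistic is the overlap of the two configurations in that subspace. The difficulty is to bound its variance when $t$ is close to $T$. Locality gives a strong bound, but only while $t$ is a small multiple of $T$. Counting eigenvalues gives a weak bound, but one that holds for all complex $t$ with real part in $[0,T]$. The variance is analytic in $t$, so we can interpolate between the two.

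\subsection{Setup}
Let $\cS$ be an $(R,\kappa,\lambda)$-slow subspace of dimension $N$. Let $J_{\cS}$ be the orthogonal projection onto $\cS$, and let $g_1,\dots,g_N$ be the local sums given by an orthonormal basis of $\cS$. With $\ff(x)=(f_a(x))_{a\in\cI}$, define
\[
O(x,y)=\ff(x)^{\top}J_{\cS}\,\ff(y)=\sum_{k=1}^Ng_k(x)g_k(y).
\]
For $X_0\sim\mu$, the first two moments of $O(X_0,X_t)$ are
\begin{equation}\label{eq:moments}
m_1(t)=\sum_k\langle g_k,e^{-tH}g_k\rangle\ge\kappa^2Ne^{-\lambda t},\qquad m_2(t)=\sum_{k,l}\langle g_kg_l,e^{-tH}(g_kg_l)\rangle .
\end{equation}
Under $\mu\otimes\mu$, the statistic has mean zero and variance $\sum_{k,l}\langle g_k,g_l\rangle^2\le CN$, by Lemma~\ref{lem:localsums}.

\subsection{Bounding the Variance at Short Times}

\begin{lemma}\label{lem:bilinear}
For every matrix $J\in\reals^{\cI\times\cI}$ and $t\ge0$, we have $\Var_\mu(\ff^{\top}J\,e^{-tH}\ff)\le Ce^{2\Delta t}\|J\|_F^2$.
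\end{lemma}
\begin{proof}
Write $\mathbf h=e^{-tH}\ff$ and $F=\ff^{\top}J\mathbf h$. Let $x\sim\mu$, and obtain $x'$ by redrawing spin $l$, so that $x'\sim\mu$ as well. Then
\[
|F(x)-F(x')|\le\osc_l\big(g_{J\mathbf h(x)}\big)+\osc_l\big(e^{-tH}g_{J^{\top}\ff(x')}\big).
\]
Square, take expectations and sum over $l$. The spectral gap and Lemma~\ref{lem:localsums} give
\[
\Var(F)\le C\,\E|J\mathbf h|^2+Ce^{2\Delta t}\,\E|J^{\top}\ff|^2 .
\]
Both expectations are at most $C\|J\|_F^2$, since $\|e^{-tH}g_u\|\le\|g_u\|\le C|u|$.
\end{proof}

\begin{lemma}\label{lem:short}
For $t\ge0$, we have $m_2(t)-m_1(t)^2\le Ce^{2\Delta t}N$.
\end{lemma}
\begin{proof}
The conditional mean of $O(X_0,X_t)$ given $X_0$ has variance at most $Ce^{2\Delta t}N$, by Lemma~\ref{lem:bilinear}. Given $X_0$, the statistic equals $g_u(X_t)$ with $u=J_{\cS}\ff(X_0)$. Its Doob martingale is $(e^{-(t-s)H}g_u)(X_s)$, and each spin is updated at rate one. So the conditional variance is at most $\int_0^t\sum_l\osc_l(e^{-sH}g_u)^2\,ds\le Ce^{2\Delta t}|u|^2$. Finally, $\E|u|^2\le CN$.
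\end{proof}

\subsection{Bounding the Second Moment up to Time $T$}

\begin{lemma}\label{lem:long}
For $0\le t\le T$, we have $m_2(t)\le CN^{2-t/T}$.
\end{lemma}
\begin{proof}
Let $\mathcal Q$ map a matrix $J\in\reals^{N\times N}$ to the centered function $\sum_{k,l}J_{kl}(g_kg_l-\langle g_k,g_l\rangle)$. It has rank at most $N^2$. By Lemma~\ref{lem:bilinear} at time zero, $\|\mathcal QJ\|\le C\|J\|_F$. The min-max principle therefore gives
\[
m_2(t)=\sum_{k,l}\langle g_k,g_l\rangle^2+\tr\big(\mathcal Q^*e^{-tH}\mathcal Q\big)\le CN+C\sum_{1\le k\le N^2}e^{-t\lambda_k}.
\]
By \eqref{eq:T}, $e^{-t\lambda_k}\le k^{-t/(2T)}$, so the last sum is at most $2N^{2-t/T}$.
\end{proof}

\subsection{Interpolating and Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At $t=(1+\ve)T$, the Cauchy--Schwarz inequality and \eqref{eq:T} give
\[
4\bar d(t)^2\le\sum_{k\ge1}e^{-2t\lambda_k}\le e^{-\ve\gamma T}\sum_{k\ge1}k^{-1-\ve/2}.
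\]
Since $T\ge c\log n$, this proves the upper bound.

For the lower bound, let $\zeta_0=1/(2+4\Delta/\gamma)$. Remove the segment $[0,\zeta_0]$ from the strip $\{0<\operatorname{Re}\zeta<1\}$, and let $h>0$ be the harmonic measure of this segment seen from the point $1-\ve$. Set $\delta=\min(h,\ve)/8$. Note that $\delta$ does not depend on $R$, $\kappa$ or $\lambda$.

Suppose that the system has an $(R,\kappa,\lambda)$-slow subspace of dimension $N\ge e^{2(1-\delta)\lambda T}$, with $\lambda\ge\gamma$. In particular $N\ge e^{\gamma T}$. Consider the entire function
\[
\Phi(\zeta)=N^{\zeta-2}\big(m_2(\zeta T)-m_1(\zeta T)^2\big).
\]
Both $m_1$ and $m_2$ are nonnegative combinations of decaying exponentials, so $|m_j(z)|\le m_j(\operatorname{Re}z)$. Since $m_1^2\le m_2$ at nonnegative real times, Lemma~\ref{lem:long} shows that $|\Phi|\le C$ on the closed strip. On $[0,\zeta_0]$, Lemma~\ref{lem:short} gives
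\[
|\Phi(\zeta)|\le CN^{\zeta-1}e^{2\Delta\zeta T}\le CN^{\zeta(1+2\Delta/\gamma)-1}\le CN^{-1/2}.
\]
The two-constants theorem \cite[Theorem 4.3.7]{Ran95} says that a subharmonic function bounded above by $M$, and by $M'\le M$ on a part of the boundary of harmonic measure $h$, is at most $hM'+(1-h)M$. Applied to $\log|\Phi|$, it gives $|\Phi(1-\ve)|\le CN^{-h/2}$.

Thus at $t=(1-\ve)T$, the variance of $O(X_0,X_t)$ is at most $CN^{1+\ve-h/2}$. Since $2\lambda T\le(1+2\delta)\log N$, \eqref{eq:moments} gives $m_1(t)^2\ge\kappa^4N^{1+\ve-2\delta}$. We apply Chebyshev's inequality to the event $\{O>m_1(t)/2\}$ under both laws, and obtain
\begin{equation}\label{eq:final}
1-\bar d(t)\le C\kappa^{-4}\big(N^{2\delta-h/2}+N^{2\delta-\ve}\big)\le C\kappa^{-4}e^{-2\delta\gamma T}.
\end{equation}

We claim that $1-\bar d((1-\ve)T)\le e^{-\delta\gamma T}$ for all systems with $n$ large enough. Otherwise there is a sequence of counterexamples with $n\to\infty$. By Theorem~\ref{thm:slow}, infinitely many of them have a slow subspace as above, with the same $R$, $\kappa$ and $\lambda$. This contradicts \eqref{eq:final}, because $T\to\infty$. The bound $T\ge c\log n$ finishes the proof.
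\end{proof}

\section{Existence of Many Slow Local Sums}\label{sec:slow}

By \eqref{eq:T}, at most $e^{2\lambda T}$ nonzero eigenvalues lie below $\lambda$. We now show that this count is nearly attained at a bounded value of $\lambda$, by modes that are visible to local sums.

\begin{theorem}\label{thm:slow}
Let $\delta\in(0,1/2)$, and consider any sequence of $(\Delta,q,\alpha)$-systems with $n\to\infty$. There are $R\ge1$, $\kappa>0$ and $\lambda\ge\gamma$ such that infinitely many of the systems have an $(R,\kappa,\lambda)$-slow subspace of dimension at least $e^{2(1-\delta)\lambda T}$.
\end{theorem}

\subsection{Overview of the Technique}
We regard $H$ as a quantum Hamiltonian, and $D_i$ as the test for an excitation at $i$. At an inverse temperature $\beta$ slightly below $2T$, the thermal state of $H$ has mean energy $\cE$ bounded away from zero. Its entropy is of order at least $\log n$ per unit of energy, and this forces a constant fraction of the excitations to lie in small isolated clusters (Section~\ref{sec:isolated}).

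To each local sum $g_u$ we attach an operator that removes such a cluster (Section~\ref{sec:removal}). The total weight of these removals is of order $\cE$. If $g_u$ has little spectral mass below $\lambda$, then its removal operator lowers the energy by nearly $\lambda$ or more (Sections~\ref{sec:bessel} and~\ref{sec:hodge}). In a thermal state, any one operator that does this has weight at most about $e^{-\beta\lambda}\cE$. So at some level $\lambda$ there must be about $e^{\beta\lambda}$ slow directions $u$ (Section~\ref{sec:count}).

On an expander, no error term may carry a factor equal to the volume of a large ball. Avoiding such factors is the purpose of Lemmas~\ref{lem:bessel} and~\ref{lem:hodge}.

\subsection{Setup}
Set $\beta=(2-\delta)T$ and
\[
Z=\tr e^{-\beta H},\qquad\rho=Z^{-1}e^{-\beta H},\qquad\psi=\rho^{1/2},\qquad e_i=\tr(\rho D_i)=\|D_i\psi\|_F^2,\qquad\cE=\sum_ie_i .
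\]
If $k$ attains the maximum in \eqref{eq:T}, then $Z\ge ke^{-\beta\lambda_k}=e^{\delta T\lambda_k}\to\infty$. So we may assume that $\cE\ge\gamma(1-1/Z)\ge\gamma/2$.

To avoid passing repeatedly to subsequences, we fix a free ultrafilter $\mathcal U$ on the sequence of systems, and write $\ulim$ for limits along it.

If $\Lambda$ is an independent set, the projections $(D_j)_{j\in\Lambda}$ commute. We denote their joint eigenprojections by
\[
\Pi_S=\prod_{j\in S}D_j\prod_{j\in\Lambda\setminus S}(I-D_j),\qquad S\subseteq\Lambda .
\]

\subsection{Showing that Many Excitations Are Isolated}\label{sec:isolated}

\begin{lemma}\label{lem:isolated}
There are $R\ge1$ and $c_0>0$ such that, for every $r>R$,
\[
\ulim\ \cE^{-1}\sum_i\tr\big(\rho\,D_iP_{B(i,r)\setminus B(i,R)}\big)\ge c_0 .
\]
\end{lemma}
\begin{proof}
Mark each vertex independently with a small probability $\theta\le1/(2\Delta)$. Let $\Lambda$ be the independent set of marked vertices that have no marked neighbor. Each vertex lies in $\Lambda$ with probability between $\theta/2$ and $\theta$. For $r\ge1$, define
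\[
Q_{i,r}=\E_\Lambda\,P_{\Lambda\cap(B(i,r)\setminus B(i,1))},\qquad s(r)=\sum_i\tr(\rho D_iQ_{i,r}),\qquad\sigma(r)=\ulim s(r)/\cE .
\]
The function $\sigma$ is nonincreasing and takes values in $[0,1]$.

\medskip\noindent\textbf{Step 1: $\sigma$ is bounded below.}
Fix $\Lambda$ and $r$. Let $p_S=\tr(\rho\Pi_S)$ and $\rho_S=\Pi_S\rho\Pi_S/p_S$, and let $\mathsf S$ denote von Neumann entropy. Replacing $\rho$ by $\sum_S\Pi_S\rho\Pi_S$ does not decrease $\mathsf S$, so
\[
\beta\cE\le\beta\cE+\log Z=\mathsf S(\rho)\le\sum_Sp_S\log(1/p_S)+\sum_Sp_S\,\mathsf S(\rho_S).
\]
Under $(p_S)$, a vertex $j\in\Lambda$ lies in $S$ with probability $e_j$. The entropy of this event is at most $e_j\log n+1/n$, so the first sum is at most $1+\log n\sum_{j\in\Lambda}e_j$. Let $U_S=\bigcup_{j\in S}B(j,r)$. The Gibbs variational principle and Lemma~\ref{lem:basic}(5) give
\[
\mathsf S(\rho_S)\le\beta_0\tr(\rho_SH_{V\setminus U_S})+2\Delta^r|S|\log q+\log2 .
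\]
Moreover,
\[
\sum_Sp_S\tr(\rho_SH_{V\setminus U_S})=\sum_i\ \sum_{S:\,S\cap B(i,r)=\emptyset}\tr(\rho\,\Pi_SD_i\Pi_S)=\sum_i\|D_iP_{\Lambda\cap B(i,r)}\psi\|_F^2 .
\]
If $\Lambda$ misses $B(i,1)$, the $i$th term equals $\tr(\rho D_iP_{\Lambda\cap(B(i,r)\setminus B(i,1))})$. The other case has probability at most $(\Delta+1)\theta$, and then the term is at most
\[
\|D_iP_{\Lambda\cap B(i,1)}\psi\|_F^2\le2e_i+2\|(I-P_{\Lambda\cap B(i,1)})\psi\|_F^2\le4\sum_{j\in B(i,1)}e_j .
\]
Averaging over $\Lambda$, we obtain
\[
\beta\cE\le\theta\cE\log n+\beta_0\big(s(r)+4(\Delta+1)^2\theta\cE\big)+2\Delta^r\cE\log q+2 .
\]
Divide by $\cE\log n$, and recall that $\beta\ge c\log n$ and $\beta_0=C\log n$. If $\theta$ is a small enough constant, we find $c_0>0$ such that $\sigma(r)\ge2c_0$ for every $r$.

\medskip\noindent\textbf{Step 2: from a sampled annulus to the whole annulus.}
Partition $V$ into $\Delta^2+1$ classes $V_k$, each with pairwise distances at least $3$. Within a class, the events $\{j\in\Lambda\}$ are independent. So for every set $A$ and every $k$,
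\[
\E_\Lambda P_{\Lambda\cap A}\le\prod_{j\in A\cap V_k}\Big(I-\frac\theta2D_j\Big)\le I-\frac\theta2\,(I-P_{A\cap V_k}).
\]
Averaging over $k$ and using Lemma~\ref{lem:detect} gives $I-\E_\Lambda P_{\Lambda\cap A}\ge c_1(I-P_A)$, with $c_1>0$ independent of $A$.

Choose $R\ge3$ with $\sigma(R-2)-\inf_r\sigma(r)\le c_0c_1$, and let $A_i=B(i,r)\setminus B(i,R)$. The sets $\Lambda\cap B(i,R-2)$ and $\Lambda\cap A_i$ are independent, so $Q_{i,r}\le Q_{i,R-2}\,\E_\Lambda P_{\Lambda\cap A_i}$, and both sides commute with $D_i$. The operator $D_iQ_{i,R-2}$ lies between $0$ and $D_i$, and it commutes with $P_A$ for all $A\subseteq A_i$. Hence
\[
s(R-2)-s(r)\ge c_1\sum_i\tr\big(\rho D_iQ_{i,R-2}(I-P_{A_i})\big)\ge c_1\Big(s(R-2)-\sum_i\tr(\rho D_iP_{A_i})\Big).
\]
Dividing by $c_1\cE$ and taking the limit proves the lemma.
\end{proof}

From now on, local sums are defined with this radius $R$.

\subsection{Removing an Isolated Excitation}\label{sec:removal}

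The projection $P_{B(i,r)}$ tests whether a ball is free of excitations, but its commutator with $H$ can grow with the size of the boundary. We use a smooth substitute. For $\tau\ge1$, let
\[
W_i=\sum_k(2\Delta)^{-d(i,k)}D_k,\qquad\Theta_i=(I+\tau W_i)^{-1},\qquad\Xi_i=(\tau W_i)^{1/2}\Theta_i .
\]
Note that $0\le W_i\le2I$, and that $\Theta_i$ and $\Xi_i$ are contractions. Since $I-P_{B(i,r)}\le\gamma^{-1}(2\Delta)^rW_i$ and $\|P_{B(i,r)}W_i\|\le2^{-r}$, we have
\begin{equation}\label{eq:theta}
\|\Theta_i(I-P_{B(i,r)})\|\le C_r\tau^{-1/2},\qquad\|P_{B(i,r)}(I-\Theta_i)\|\le\tau2^{-r}.
\end{equation}

\begin{definition}
For two collections of operators $(Y_s)$ and $(Y'_s)$, depending on the system and on $\tau$, we write $Y_s\approx Y'_s$ if
$\displaystyle\lim_{\tau\to\infty}\ulim\cE^{-1}\sum_s\|Y_s-Y'_s\|_F^2=0$.
\end{definition}

\begin{lemma}\label{lem:negligible}
Suppose that $(Y_s)$ does not depend on $\tau$ and that $\sum_s\|Y_s\|_F^2\le C\cE$. Fix $r$, and let $i_s,j_s$ be vertices with $d(i_s,j_s)\le r$. Then
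\[
[H,\Theta_{j_s}]\,Y_s\approx0\qquad\text{and}\qquad\Theta_{j_s}Y_s\approx\Theta_{i_s}P_{B(i_s,r)}Y_s .
\]
\end{lemma}
\begin{proof}
We first show that $\Xi_{j_s}Y_s\approx0$. The measures $A\mapsto\cE^{-1}\sum_s\|\one_A(W_{j_s})Y_s\|_F^2$ on $[0,2]$ have bounded mass, so they converge weakly along $\mathcal U$ to a finite measure $\nu$. Therefore
\[
\ulim\cE^{-1}\sum_s\|\Xi_{j_s}Y_s\|_F^2=\int\frac{\tau x}{(1+\tau x)^2}\,d\nu(x),
\]
which tends to zero as $\tau\to\infty$, by dominated convergence.

Write $W_j=\sum_kw_kD_k$. Then $[H,W_j]=\sum(w_l-w_k)D_kD_l$, where the sum is over ordered pairs of neighbors. For such pairs $|w_l-w_k|\le\sqrt{2\Delta w_kw_l}$. By Cauchy--Schwarz,
\[
|\langle g,[H,W_j]f\rangle|\le C\|W_j^{1/2}g\|\,\|W_j^{1/2}f\| .
\]
Since $[H,\Theta_j]=-\tau\Theta_j[H,W_j]\Theta_j$, we get $\|[H,\Theta_j]f\|\le C\|\Xi_jf\|$. This proves the first claim.

If $d(i,j)\le r$, the weights in $W_i$ and $W_j$ agree up to a factor $(2\Delta)^r$. Hence $|\langle g,(W_j-W_i)f\rangle|\le C_r\|W_i^{1/2}g\|\,\|W_j^{1/2}f\|$. The identity $\Theta_i-\Theta_j=\tau\Theta_i(W_j-W_i)\Theta_j$ then gives $\|(\Theta_i-\Theta_j)f\|\le C_r\|\Xi_jf\|$. Together with \eqref{eq:theta}, this proves the second claim.
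\end{proof}

A \emph{field} is a tuple $v=(v_j)_{j\in V}$ of functions with $D_jv_j=v_j$. Its norm is given by $\|v\|^2=\sum_j\|v_j\|^2$. We set $\nabla f=(D_jf)_j$ and $\dv v=\sum_jv_j$, so that $\dv=\nabla^*$ and $H=\dv\nabla$.

\begin{definition}
A family of fields $(v^a)_{a\in\cI}$, not depending on $\tau$, is \emph{local} if there is a constant $\ell$, the same for all the systems, with the following property. Each $v^a_j$ vanishes unless $j\in B(i_a,\ell)$, depends only on the spins in $B(i_a,\ell)$, and is bounded by $\ell$. For $u\in\reals^{\cI}$ we write $v^u=\sum_au_av^a$.
\end{definition}

The basic example is the field $\phi^a$ whose only nonzero component is $f_a$, at the vertex $i_a$. It satisfies $\dv\phi^u=g_u$. If $(v^a)$ is local with constant $\ell$, then $(\nabla\dv v^a)$ is also local, and its components vanish outside $B(i_a,\ell)$.

We define the removal map $Y$, and a map $\cL$ on operators, by
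\[
Y(v)=\sum_j\Theta_jM_{v_j}D_j\psi,\qquad\cL Y=YH-HY .
\]
The map $\cL$ is self-adjoint for the Frobenius inner product. In an eigenbasis of $H$, it multiplies the $(l,k)$ entry by $\lambda_k-\lambda_l$, which is the energy lost in passing from state $k$ to state $l$.

\begin{lemma}\label{lem:weight}
There is $c_*>0$ such that $\ulim\cE^{-1}\sum_a\|Y(\phi^a)\|_F^2\ge c_*$ for every $\tau$.
\end{lemma}
\begin{proof}
Let $B=B(i,r)$ and $A=B\setminus B(i,R)$. By \eqref{eq:parts}, for $a=(i,z)$,
\[
P_BM_{f_a}D_i=P_BM_{\one_z}D_i=P_BM_{\one_z}P_AD_i .
\]
A function $f$ in the range of $P_A$ is determined by the spins in $B(i,R)$ and those outside $B$. So Lemma~\ref{lem:basic}(4) gives $\sum_z\|P_B(\one_zf)\|^2\ge b^{2\Delta^R}\|f\|^2$. By Lemma~\ref{lem:isolated},
\[
\ulim\cE^{-1}\sum_a\|P_{B(i_a,r)}M_{f_a}D_{i_a}\psi\|_F^2\ge c_*:=b^{2\Delta^R}c_0 .
\]
By \eqref{eq:theta}, $\|P_BM_{f_a}D_i\psi\|_F\le\|Y(\phi^a)\|_F+\tau2^{-r}\sqrt{e_i}$. Now let $r\to\infty$.
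\end{proof}

\begin{lemma}\label{lem:intertwine}
For every local family, $\cL Y(v^a)\approx Y(\nabla\dv v^a)$. If two local families have the same divergences, then $Y(v^a)\approx Y(\tilde v^a)$.
\end{lemma}
\begin{proof}
Write $i=i_a$, $O_j=M_{v^a_j}D_j$ and $B=B(i,r)$, for any fixed $r>\ell$. The operators $O_j\psi$, indexed by the pairs $(a,j)$ with $j\in B(i,\ell)$, satisfy the hypothesis of Lemma~\ref{lem:negligible}. That lemma and \eqref{eq:parts} give
\begin{equation}\label{eq:onlydiv}
Y(v^a)\approx\Theta_iP_B\sum_jO_j\psi=\Theta_iP_BM_{\dv v^a}\psi .
\end{equation}
This proves the second claim.

For the first, note that $\psi$ commutes with $H$, and that $O_j$ commutes with $D_k$ for $k\notin B$. Thus
\[
\cL Y(v^a)=\sum_j[\Theta_j,H]\,O_j\psi+\sum_j\Theta_j[O_j,H_B]\,\psi .
\]
We have $\|[O_j,H_B]\psi\|_F^2\le C\sum_{k\in B}e_k$, so Lemma~\ref{lem:negligible} applies to both sums. Using $P_BH_B=0$ and \eqref{eq:parts}, we get
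\[
\cL Y(v^a)\approx\Theta_iP_B\sum_jO_jH_B\psi=\Theta_iP_BM_{H\dv v^a}\psi .
\]
Now apply \eqref{eq:onlydiv} to the family $\nabla\dv v^a$.
\end{proof}

\subsection{Bounding Removals by the Norm of the Field}\label{sec:bessel}

For a subspace $\cK\subseteq\reals^{\cI}$, the notation $\sum_{u:\cK}$ means a sum over an orthonormal basis of $\cK$. The point of the next bound is that it does not depend on the range of the family.

\begin{lemma}\label{lem:bessel}
Let $(v^a)$ be a local family and let $\sigma>0$ be a constant. Suppose that in each system $\cK$ is a subspace on which $\|v^u\|\le\sigma|u|$. Then
\[
\limsup_{\tau\to\infty}\ \ulim\ \cE^{-1}\sum_{u:\cK}\|Y(v^u)\|_F^2\le\sigma^2 .
\]
\end{lemma}

To prove this, we first show that the spins far from an isolated excitation rarely bias the spins near it. Fix $L\ge1$ and a set $\Lambda$ with pairwise distances greater than $L+2$. For $r>L$, $j\in\Lambda$ and $z\in\Omega_{B(j,L)}$, let
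\[
Q_j=D_j\,P_{(\Lambda\cap B(j,2r+2))\setminus\{j\}},\qquad h_{j,z}=\big|P_{B(j,r)}\one_z-\mu(z)\big| .
\]

\begin{lemma}\label{lem:boundary}
For every $p\ge2$ there is $r_0=r_0(p,L)$ such that, for all $r\ge r_0$ and all choices of $z_j\in\Omega_{B(j,L)}$,
\[
\sum_{j\in\Lambda}\tr\big(\rho\,Q_jM_{h_{j,z_j}}Q_j\big)\le C_L\,\cE/p .
\]
\end{lemma}
\begin{proof}
For $S\subseteq\Lambda$, let $S^\circ$ consist of the points of $S$ that have no other point of $S$ within distance $2r+2$. Let $F_S=\sum_{j\in S^\circ}h_{j,z_j}$. Since $h_{j,z_j}$ depends only on $B(j,r+1)$, the sum in the lemma equals $\sum_S\tr(\rho\,\Pi_SM_{F_S}\Pi_S)$.

We claim that $\log\E e^{pF_S}\le C_L|S|$ when $r$ is large. Let $U$ be the union of the balls $B(j,r)$ for $j\in S^\circ$. These balls are pairwise non-adjacent. So $F_S$ is the maximum of $P_Ug$ over the at most $2^{|S|}$ functions $g=\sum_{j\in S^\circ}\pm(\one_{z_j}-\mu(z_j))$. Choose $s$ so that $e^{-sH}$ is a contraction from $L^2$ to $L^{p^2}$. By Lemma~\ref{lem:speed},
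\[
\|e^{-sH_U}g-e^{-sH}g\|_\infty\le2\Delta^L|S|\sum_{m>r-L}\frac{(\Delta s)^m}{m!}\le\frac{|S|}p
\]
for $r\ge r_0$. Since $P_Ug=P_Ue^{-sH_U}g$, Jensen's inequality and Lemma~\ref{lem:basic}(2,3) give
\[
\E e^{pP_Ug}\le e^{|S|}\,\E\exp\big(p\,e^{-sH}g\big)\le e^{|S|}\,\E\big[(e^{-sH}e^{g/p})^{p^2}\big]\le e^{|S|}\big(\E e^{2g/p}\big)^{p^2/2}\le e^{C_L|S|}.
\]
Summing over the signs proves the claim.

The entropy inequality and Definition~\ref{def:system} now give, for every $f$,
\[
p\,\E[F_Sf^2]\le\Ent(f^2)+\|f\|^2\log\E e^{pF_S}\le\alpha^{-1}\langle f,Hf\rangle+C_L|S|\,\|f\|^2 .
\]
Therefore
\[
p\sum_S\Pi_SM_{F_S}\Pi_S\le\alpha^{-1}\sum_S\Pi_SH\Pi_S+C_L\sum_{j\in\Lambda}D_j .
\]
A vertex $k$ has at most one neighbor $j$ in $\Lambda$. If it has none, then $\sum_S\Pi_SD_k\Pi_S=D_k$. Otherwise this sum is $(I-D_j)D_k(I-D_j)+D_jD_kD_j\le2D_k+3D_j$. So the right side above is at most $C_LH$. Take the trace against $\rho$.
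\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bessel}]
Each $v^u_j$ depends only on $B(j,L)$, where $L=2\ell$. Summing over $j\in V$ and $z\in\Omega_{B(j,L)}$, we can write
\[
Y(v^u)=\sum_{j,z}\sqrt{\mu(z)}\,v^u_j(z)\cdot\frac{\Theta_jM_{\one_z}D_j\psi}{\sqrt{\mu(z)}} .
\]
The map $u\mapsto(\sqrt{\mu(z)}\,v_j^u(z))_{j,z}$ has norm at most $\sigma$ on $\cK$. Hence
\[
\sum_{u:\cK}\|Y(v^u)\|_F^2\le\sigma^2\Gamma,\qquad\text{where}\quad\Gamma=\sum_{j,z}\frac{\|\Theta_jM_{\one_z}D_j\psi\|_F^2}{\mu(z)} .
\]
Partition $V$ into at most $2\Delta^{L+2}$ sets $\Lambda$ as above, and define $Q_j$ using the set that contains $j$. Then $P_{B(j,2r+2)}M_{\one_z}D_j=P_{B(j,2r+2)}P_{B(j,r)}M_{\one_z}Q_j$. So by \eqref{eq:theta},
\[
\|\Theta_jM_{\one_z}D_j\psi\|_F\le\|P_{B(j,r)}M_{\one_z}Q_j\psi\|_F+C_r\tau^{-1/2}\sqrt{e_j}.
\]
The conditional Cauchy--Schwarz inequality gives, for every $f$,
\[
\|P_{B(j,r)}(\one_zf)\|^2\le\E\big[(P_{B(j,r)}\one_z)\,\one_zf^2\big]\le\mu(z)\,\E[\one_zf^2]+\E[h_{j,z}f^2].
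\]
Apply this to the columns of $Q_j\psi$, divide by $\mu(z)\ge b^{2\Delta^L}$, and sum over $j$ and $z$. The first terms contribute $\sum_j\|Q_j\psi\|_F^2\le\cE$. By Lemma~\ref{lem:boundary}, the second terms contribute at most $C_L\cE/p$ when $r=r_0(p,L)$. Thus
\[
(\Gamma/\cE)^{1/2}\le(1+C_L/p)^{1/2}+C_{r,L}\,\tau^{-1/2}.
\]
Let $\tau\to\infty$, and then $p\to\infty$.
\end{proof}

\subsection{Finding Small Local Fields with Given Divergence}\label{sec:hodge}

By the spectral gap, a centered function $g$ is the divergence of a field of norm at most $\gamma^{-1/2}\|g\|$. We need to achieve this with local fields.

\begin{lemma}\label{lem:hodge}
For every local family $(v^a)$ and every $\ve>0$, there is a local family $(\tilde v^a)$ with the same divergences such that
\[
\|\tilde v^u\|\le\gamma^{-1/2}\|\dv v^u\|+\ve|u|\qquad\text{for all }u\in\reals^{\cI}.
\]
\end{lemma}
\begin{proof}
For $A\subseteq V$, let $v_A$ be the field $v$ with its components outside $A$ set to zero, and let $\nabla_Af=(\nabla f)_A$. Let $Z_A$ be the orthogonal projection onto the fields that vanish outside $A$ and have divergence zero. With $H_A^+$ denoting the pseudoinverse,
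\begin{equation}\label{eq:ZA}
Z_Av=v_A-\nabla_AH_A^+\dv v_A,\qquad\|\nabla_AH_A^+\dv v_A\|^2\le\gamma^{-1}\|\dv v_A\|^2 .
\end{equation}

\medskip\noindent\textbf{Step 1: a contraction.}
Let $w=Z_Av$ and $j\in A$. Then $Z_{A\setminus j}v=Z_{A\setminus j}w$ and $\dv w_{A\setminus j}=-w_j$. So \eqref{eq:ZA} gives
\[
\|Z_Av\|^2-\|Z_{A\setminus j}v\|^2\le C_0\|w_j\|^2,\qquad C_0=1+1/\gamma .
\]
Let $A$ contain each vertex independently with probability $\theta$, and let $F(\theta)=\E_A\|Z_Av\|^2$. By Russo's formula,
\[
\theta F'(\theta)=\E_A\sum_{j\in A}\big(\|Z_Av\|^2-\|Z_{A\setminus j}v\|^2\big)\le C_0F(\theta).
\]
Integrating gives $\theta^{C_0}Z_V\le\E_AZ_A\le Z_V$. Fix $\theta=1/(2\Delta^2)$ and let $K=I-\E_AZ_A$. This operator is a contraction, it preserves divergences, and
\begin{equation}\label{eq:Km}
\|K^mv\|\le\|(I-Z_V)v\|+(1-\theta^{C_0})^m\|v\|\le\gamma^{-1/2}\|\dv v\|+(1-\theta^{C_0})^m\|v\| .
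\end{equation}

\medskip\noindent\textbf{Step 2: truncation.}
Let $(v^a)$ be any local family, with constant $\ell$. Let $A'$ be the union of the connected components of $A$ that meet $B(i_a,\ell)$. For $k\in A\setminus A'$, the projection $D_k$ commutes with $H_{A'}$ and annihilates $\dv v^a_A$. Hence \eqref{eq:ZA} shows that $Z_Av^a=Z_{A'}v^a$.

Let $s_a$ be the least $s\ge0$ with $A'\subseteq B(i_a,\ell+s)$. Counting paths gives $\Pr[s_a=s]\le C(\Delta\theta)^s$. The field
\[
y^{a}_{(s)}=\E_A\big[\one\{s_a=s\}\,Z_Av^a\big]
\]
has divergence zero and norm at most $C(\Delta\theta)^s$. Its components vanish outside $B(i_a,\ell+s)$ and depend only on $B(i_a,\ell+s+1)$. By Lemma~\ref{lem:basic}(4) they are bounded, so $(y^a_{(s)})$ is a local family for each fixed $s$. By \eqref{eq:schur} with $r=2(\ell+s)$,
\[
\|y^u_{(s)}\|\le C(\Delta^2\theta)^s|u|=C2^{-s}|u| .
\]
We have $Kv^a=v^a-\sum_{s\ge0}y^a_{(s)}$. Truncating this series gives a local family with the same divergences as $(v^a)$, which is as close as we wish to $u\mapsto Kv^u$ in operator norm.

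\medskip
To finish, note that $\|v^u\|\le C|u|$ by \eqref{eq:schur}. Choose $m$ so that the last term of \eqref{eq:Km} is at most $\ve|u|/2$ for the field $v^u$. Then apply Step 2 $m$ times, with error $\ve/(2m)$ each time.
\end{proof}

\subsection{Counting Slow Directions and Completing the Proof}\label{sec:count}

We need two more lemmas. The first says that an operator that lowers the energy substantially has little weight in the thermal state.

\begin{lemma}\label{lem:kms}
If $|u|=1$ and $\beta\omega\ge1$, then $\|\one_{(\omega,\infty)}(\cL)\,Y(\phi^u)\|_F^2\le4(\cE+\omega)e^{-\beta\omega}$.
\end{lemma}
\begin{proof}
For every $f$,
\[
\Big\|\sum_i\Theta_iM_{\phi^u_i}D_if\Big\|\le\sum_i2|u_i|\,\|D_if\|\le2\|H^{1/2}f\| .
\]
So $Y(\phi^u)=AH^{1/2}\psi$ for an operator $A$ with $\|A\|\le2$. Work in an eigenbasis of $H$, and write $\rho_k=e^{-\beta\lambda_k}/Z$. The function $x\mapsto(\lambda_l+x)e^{-\beta x}$ is decreasing for $x\ge\omega$. Hence the quantity to be bounded is
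\[
\sum_{k,l:\ \lambda_k-\lambda_l>\omega}A_{lk}^2\,\lambda_k\rho_k\le e^{-\beta\omega}\sum_l\rho_l(\lambda_l+\omega)\sum_kA_{lk}^2\le4(\cE+\omega)e^{-\beta\omega}.\qedhere
\]
\end{proof}

The second provides a spectral filter that is a polynomial, and therefore preserves locality.

\begin{lemma}\label{lem:filter}
For all $\omega,\eta,\ve>0$ there is a polynomial $p$, the same for all the systems, such that $p\ge1$ on $(-\infty,\omega-\eta]$ and $\|\one_{[\omega,\infty)}(H)\,p(H)g_u\|\le\ve|u|$ for all $u$.
\end{lemma}
\begin{proof}
Let $C_1$ be the constant in Lemma~\ref{lem:localsums}, let $\mathsf T_k$ be the $k$th Chebyshev polynomial, and set
\[
p_0(x)=\mathsf T_k\Big(1-\frac{x-\omega}{2C_1k}\Big).
\]
We have $|\mathsf T_k(y)|\le1$ for $|y|\le1$, and $|\mathsf T_k(y)|\le(2|y|)^k$ otherwise. So $|p_0(x)|\le1+(x/(C_1k))^k$ for $x\ge\omega$. By Lemma~\ref{lem:localsums}, $\|\one_{[\omega,\infty)}(H)p_0(H)g_u\|\le(C_1+1)|u|$. For $x\le\omega-\eta$,
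\[
p_0(x)\ge p_0(\omega-\eta)\ge\tfrac12\big(1+\sqrt{\eta/(C_1k)}\big)^k,
\]
which tends to infinity with $k$. Take $p=p_0/p_0(\omega-\eta)$ with $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Let $\eta=\delta\gamma/4$ and $\omega_m=\gamma+m\eta$. Since $|\cI|\le Cn$ and $\beta\ge c\log n$, we can fix $M\ge1$ such that $|\cI|e^{-\beta(\omega_M-\eta)}\to0$. Choose $\ve>0$ so that $\sigma=(1+2\gamma^{-1/2})\ve$ satisfies $(M+1)\sigma^2\le c_*/2$. For $0\le m\le M$, let $p_m$ be the polynomial of Lemma~\ref{lem:filter} for $(\omega_m,\eta,\ve)$. Finally, choose $\kappa>0$ so that $\kappa|p_m|\le\ve$ on $[0,\omega_m]$ for all $m\le M$.

Let $\cS_m$ be the span of the right singular vectors of the map $u\mapsto\one_{[0,\omega_m)}(H)g_u$ whose singular values exceed $\kappa$. This subspace is $(R,\kappa,\omega_m)$-slow, and
\begin{equation}\label{eq:filtered}
\|p_m(H)g_u\|\le2\ve|u|\qquad\text{for }u\perp\cS_m .
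\end{equation}
Local sums are centered, so $\cS_0=\{0\}$. For $m<M$, let $\cK_m$ be the orthogonal complement of $\cS_0+\dots+\cS_m$ in $\cS_0+\dots+\cS_{m+1}$. Let $\cK_M=(\cS_0+\dots+\cS_M)^\perp$. Then $\reals^{\cI}$ is the orthogonal sum of the $\cK_m$. Also $\cK_m\perp\cS_m$ for all $m$, and $\dim\cK_m\le\dim\cS_{m+1}$ for $m<M$.

Fix $m$, and let $\chi$ be the indicator of $(-\infty,\omega_m-\eta]$. The family $v^a=p_m(\nabla\dv)\phi^a$ is local, and $\dv v^u=p_m(H)g_u$. By Lemma~\ref{lem:intertwine}, for each fixed $k$,
\[
N^a_k:=Y\big((\nabla\dv)^{k+1}\phi^a\big)-\cL\,Y\big((\nabla\dv)^k\phi^a\big)\approx0 .
\]
Telescoping gives
\[
Y(v^a)=p_m(\cL)\,Y(\phi^a)+\sum_{k<\deg p_m}r_k(\cL)\,N^a_k ,
\]
where the $r_k$ are fixed polynomials of degree less than $\deg p_m$. Since $p_m\ge1$ on the support of $\chi$, the function $\chi/p_m$ (taken to be zero off this support) is bounded by $1$, and each $\chi r_k/p_m$ is bounded. Let $(\tilde v^a)$ be the family given by Lemma~\ref{lem:hodge}. Applying $(\chi/p_m)(\cL)$ to the last display, and using Lemma~\ref{lem:intertwine} again, we get
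\[
\chi(\cL)\,Y(\phi^a)\approx(\chi/p_m)(\cL)\,Y(v^a)\approx(\chi/p_m)(\cL)\,Y(\tilde v^a).
\]
By \eqref{eq:filtered}, $\|\tilde v^u\|\le\sigma|u|$ on $\cK_m$. The sum of squared errors over an orthonormal basis of $\cK_m$ is at most the same sum over the standard basis of $\reals^{\cI}$. So Lemma~\ref{lem:bessel} yields
\[
\limsup_{\tau\to\infty}\ \ulim\ \cE^{-1}\sum_{u:\cK_m}\|\chi(\cL)\,Y(\phi^u)\|_F^2\le\sigma^2 .
\]

Lemma~\ref{lem:kms} bounds the complementary part $(1-\chi)(\cL)Y(\phi^u)$, uniformly in $\tau$. We sum over $m$, and use Lemma~\ref{lem:weight} and $\cE\ge\gamma/2$. This gives
\[
c_*\le(M+1)\sigma^2+C\sum_{m=0}^M\ulim\ (\dim\cK_m)\,e^{-\beta(\omega_m-\eta)} .
\]
The first term is at most $c_*/2$, and the summand with $m=M$ is zero. Hence some summand with $m<M$ is positive. Set $\lambda=\omega_{m+1}$. Then $\dim\cS_{m+1}\ge c\,e^{\beta(\lambda-2\eta)}$ for infinitely many of the systems. Finally,
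\[
\beta(\lambda-2\eta)\ge2(1-\delta/2)^2\lambda T=2(1-\delta)\lambda T+\delta^2\lambda T/2 ,
\]
and the last term absorbs the constant $c$, because $T\to\infty$.
\end{proof}

\end{document}
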